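# Fluctuations of the biased random walk in positive random conductances on $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the biased random walk in i.i.d. positive conductances on $\mathbb Z^d$, $d\ge2$. For every law of the conductances, we determine the order of the displacement up to constants. We then give a necessary and sufficient condition for the central limit theorem, which confirms and sharpens a prediction of Fribergh. When this condition fails and the tails at $0$ and $\infty$ are regularly varying with positive indices, we identify the fluctuations. They may be stable and non-Gaussian even for bounded conductances. All the limit theorems hold in almost every environment.

## 1. Introduction

A random walk pushed through a disordered medium can be held for a long time by small regions called traps. Strong trapping reduces the speed to zero. Weaker trapping leaves the speed positive but may destroy the Gaussian fluctuations. Both effects have been studied in detail on $\mathbb Z$ and on trees; see the survey [BF], and [BeS] for conductances on $\mathbb Z$. Less is known on $\mathbb Z^d$. On supercritical percolation clusters, the zero-speed regime was characterized in [FH], and the polynomial order of the anomalous ballistic fluctuations was found in [BC].

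For uniformly elliptic conductances, Shen [Sh] proved that the biased walk has positive speed and satisfies an annealed central limit theorem. Fribergh [F] removed uniform ellipticity. He showed that the speed is positive exactly when the conductances have finite mean, and that the displacement is $n^{\gamma+o(1)}$ when their tail has exponent $\gamma<1$. For regularly varying tails of index $\gamma<1$, Fribergh and Kious [FK] obtained the annealed scaling limit. Its quenched version was proved by Fribergh, Lions and Scali [FLS] for $d\ge5$, and by De Ambroggio and Scali [DS] for $d\ge2$.

These works do not describe the fluctuations around a positive speed without uniform ellipticity. It was predicted in [F, Section 3] that the central limit theorem depends on the tails of the conductances at both $\infty$ and $0$, and to our knowledge this has remained open. For i.i.d. site environments, Scali [Sc] derives the quenched central limit theorem from condition $(T)_\gamma$ and a finite second moment of regeneration times. In the present model, the main difficulty is to decide when that moment is finite.

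In this paper we estimate the truncated moments of regeneration times up to constants, for an arbitrary law of the conductances, and deduce the limit theorems.

## 2. Model

Let $d\ge2$. Under $\mathbf P$, the edges of $\mathbb Z^d$ carry i.i.d. variables $c_*(e)\in(0,\infty)$, which form the environment $\omega$. Fix $\lambda>0$ and a unit vector $\vec\ell$, and call $h(x)=x\cdot\vec\ell$ the *height* of $x$. For neighbors $x\sim y$, set
$$c(x,y)=c_*([x,y])e^{\lambda(h(x)+h(y))},\qquad \pi(x)=\sum_{y\sim x}c(x,y).$$
Under the quenched law $P^\omega_x$, the walk $(X_n)$ starts at $x$ and has transition probabilities $c(y,z)/\pi(y)$. We write $P^\omega=P_0^\omega$, and $\mathbb P=\mathbf E P^\omega$ for the annealed law. Let $\Delta_n=\inf\{k:h(X_k)>n\}$.

## 3. Results

Our first theorem makes no assumption on the law of $c_*$. It refines the estimate $n^{\gamma+o(1)}$ of [F, Theorem 3.1].

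**Theorem 3.1.** *Let $s(n)=n/\mathbf E[c_*\wedge n]$. For $\mathbf P$-a.e. $\omega$,*
$$\lim_{A\to\infty}\liminf_{n\to\infty}P^\omega\big[A^{-1}s(n)\le X_n\cdot\vec\ell\le A\,s(n)\big]=1 .$$

Let $m=4d-2$, the number of edges adjacent to a given edge. Let $c_*,c_*^{(1)},\dots,c_*^{(m)}$ be independent copies of the conductance, and put
$$b=1\wedge\max_{i\le m}c_*^{(i)},\qquad \varphi_p(s)=1\wedge s^p,\qquad V_p(a)=\mathbf E\Big[b\,\varphi_p\Big(\frac{c_*}{ab}\Big)\Big],\qquad V=V_2 .$$

Our main result is the following.

**Theorem 3.2.** *The following are equivalent.*

1. *$\mathbf E[c_*^2]<\infty$ and $\mathbf E\big[\min_{i\le 4d-2}1/c_*^{(i)}\big]<\infty$.*
2. *There are a deterministic $v\neq0$ and a deterministic positive definite matrix $\Sigma$ such that, for $\mathbf P$-a.e. $\omega$, the process $(X_{\lfloor nt\rfloor}-ntv)/\sqrt n$ converges in law under $P^\omega$, in the Skorokhod topology, to Brownian motion with covariance $\Sigma$.*
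3. *For some $v\ne0$, the sequence $(X_n-nv)/\sqrt n$ is tight under $\mathbb P$.*

The prediction in [F] was that an annealed central limit theorem holds if $\mathbf P[c_*\ge x]\le x^{-2-\varepsilon}$ and $\mathbf P[1/c_*\ge x]\le x^{-1/(4d-2)-\varepsilon}$. These bounds imply (1).

To describe what happens when (1) fails, write $\mathrm{RV}(\rho)$ for the functions regularly varying at infinity with index $\rho$. Consider the following assumptions, in which $\varepsilon$ is some positive number.

- **(S1)** $\mathbf P[c_*>t]\in\mathrm{RV}(-\alpha)$ with $0<\alpha<2$, and $\mathbf E[b^{1-\alpha-\varepsilon}]<\infty$.
- **(S2)** $\mathbf P[c_*<1/t]\in\mathrm{RV}(-\beta)$ with $\alpha:=1+m\beta\in(1,2)$, and $\mathbf E[c_*^{\alpha+\varepsilon}]<\infty$.
- **(S3)** $\mathbf P[c_*<1/t]\in\mathrm{RV}(-\beta)$ with $\alpha:=1+m\beta\in(1,2)$, and $\mathbf P[c_*>t]\in \mathrm{RV}(-\alpha)$.
- **(G)** $a^2V(a)$ is slowly varying and unbounded. In this case we set $\alpha=2$.

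**Theorem 3.3.** *Assume one of these four conditions. There are deterministic sequences $a_n\in\mathrm{RV}(1/\alpha)$ and $\mu_n$, with $nV(a_n)$ bounded away from $0$ and $\infty$, and a nondegenerate $\alpha$-stable Lévy process $\mathcal S$ without negative jumps, such that the following holds. For $\mathbf P$-a.e. $\omega$, under $P^\omega$ and in the sense of finite-dimensional distributions,*
$$\frac{\Delta_{nt}-nt\mu_n}{a_n}\Longrightarrow\mathcal S_t .$$
*If $\alpha>1$, the velocity $v$ is nonzero and, in the same sense,*
$$\frac{X_{\lfloor nt\rfloor}-ntv}{a_n}\Longrightarrow-v\,\mathcal S_{t\,h(v)} .$$
*One may choose $a_n$ by $nW(a_n)\to1$, with $W(a)=\mathbf P[c_*>a]$ under (S1) and $W(a)=a^{-1}\mathbf P[c_*<1/a]^m$ under (S2).*

Suppose that $\mathbf P[c_*>t]\in\mathrm{RV}(-\gamma)$ and $\mathbf P[c_*<1/t]\in\mathrm{RV}(-\beta)$ with $\gamma,\beta>0$. Then Theorems 3.2 and 3.3 cover every case, and the relevant index is
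$$\min\{\gamma,\ 1+(4d-2)\beta,\ 2\}.$$
Indeed, when $\min\{\gamma,1+m\beta\}=2$, the function $\mathbf E[b;\,c_*/b>t]$ is in $\mathrm{RV}(-2)$ by the product theorem of [EG], so $a^2V(a)$ is slowly varying. As an example, bounded conductances with $\mathbf P[c_*<x]\sim x^\beta$ and $\beta<1/(4d-2)$ give positive speed and stable fluctuations of order $n^{1/(1+(4d-2)\beta)}$.

For $\alpha<1$, Theorem 3.3 is not new, and [FK, DS] prove more. We do not obtain a limit law in the cases where $\mathbf P[c_*<1/t]$ is slowly varying and $\gamma\geq 1$.

The heuristic behind $V_p$ combines the two traps described in [F]. An edge of conductance $c_*$, whose best neighboring edge has conductance $b$, is entered with probability of order $b$. It then holds the walk for a time of order $c_*/b$. Theorem 6.1 shows that all other traps together change this picture only by a constant factor.

Section 4 recalls three estimates from [F], and Section 5 constructs regeneration times. Section 6 bounds their truncated moments, and Section 7 finds their tails. Section 8 compares the quenched and annealed laws. The theorems are proved in Section 9.

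## 4. Notations

Choose the basis of $\mathbb Z^d$ so that $h(e_1)\ge\dots\ge h(e_d)\ge0$. Then $h(e_1)\ge1/\sqrt d$. Distances are Euclidean. Let $B(L,L')$ be the box centered at $0$ with half-side $L$ in the direction $\vec\ell$ and $L'$ in $d-1$ orthogonal directions. A *ladder time* is an $n\ge0$ such that $h(X_n)>h(X_j)$ for all $j<n$.

Fix a large $K$. An edge is *normal* if $c_*(e)\in[1/K,K]$, and a vertex is *open* if all its edges are normal. A vertex is *good* if it starts an infinite path of open vertices whose odd-numbered steps are $e_1$ and whose even-numbered steps lie in $\{e_1,\dots,e_d\}$. Otherwise it is *bad*. We use the following results of [F].

- **(F1)** (Theorem 5.1 and Lemma 7.3.) Fix $\alpha_0>d+3$. With $\mathbb P$-probability at least $1-Ce^{-cL}$, the walk leaves $B(L,L^{\alpha_0})$ at a height larger than $L$, and never reaches a height $\le-L$.
- **(F2)** (Lemma 6.5.) For every $M$ and all large $K$, with $\mathbb P$-probability at least $1-CL^{-M}$ there is a ladder time $n\ge1$ with $X_n$ open and $h(X_n)<L$.
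- **(F3)** (Lemma 5.1.) For large $K$, the connected component of bad vertices containing a given point has diameter at least $L$ with probability at most $Ce^{-\xi(K)L}$, where $\xi(K)\to\infty$ as $K\to\infty$.

Constants $c,C$ may change from line to line and may depend on $K$, except in expressions $e^{Cr}$ and $k^C$, where $C$ is independent of $K$. We write $f\asymp g$ for $cg\le f\le Cg$. We use standard facts on electrical networks [LP] and regular variation [BGT].

## 5. Regeneration times

We modify the construction of [SZ] by marking some steps, so that the blocks become i.i.d. This device is taken from [FK] and [GMP].

Let $\kappa=e^{-2\lambda}/(4dK^2)$. From a vertex whose edges all satisfy $c_*\le K$, a step along a normal edge has probability at least $2\kappa$. At an open vertex, we split the step $e_1$ into a *forced* step, of probability $\kappa$, and an unforced step. All other steps are unforced. From now on paths carry these marks, and $p^\omega(\zeta)$ is the quenched probability of a finite marked path $\zeta$.

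A time $n\geq 1$ is a *candidate* if $n-1$ is a ladder time and the $n$th step is forced. We also call $X_n$ a candidate. It is *violated* when the walk later goes strictly lower than $X_n$. The candidates that are never violated are the *regeneration times* $\tau_1<\tau_2<\cdots$. With $\tau_0=0$, put
$$Z_k=X_{\tau_{k+1}}-X_{\tau_k},\qquad J_k=\tau_{k+1}-\tau_k,\qquad \chi_k=\max_{\tau_k\le n\le\tau_{k+1}}|X_n-X_{\tau_k}| .$$
Note that $h(Z_k)\ge1/\sqrt d$. Let $D=\inf\{n:h(X_n)<h(X_0)\}$, and define
$$\mathbf P^\circ=\mathbf P[\,\cdot\mid -e_1\text{ is open}],\qquad \mathbb P^\circ=\mathbf E^\circ P^\omega,\qquad\hat{\mathbb P}=\mathbb P^\circ[\,\cdot\mid D=\infty].$$
Under $\hat{\mathbb P}$ we write $(Z,J,\chi)$ for $(Z_0,J_0,\chi_0)$.

Let $\zeta$ end at a candidate $y$. Then $p^\omega(\zeta)$ is the product of $\mathbf 1\{y-e_1\text{ is open}\}$ and a function of the edges having both endpoints lower than $y$. Until it goes lower than $y$, the walk started at $y$ uses none of those edges. Hence, if $f$ is a function of those edges and $\mathcal A$ is an event determined by the path up to time $D$,
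$$\mathbb E\big[f;\ X\text{ starts with }\zeta,\ X_{|\zeta|+\cdot}-y\in\mathcal A\big]=\mathbf E[f\,p^\omega(\zeta)]\;\mathbb P^\circ[\mathcal A].\tag{5.1}$$
The same argument applies to two independent walks in one environment, following paths that end at the same candidate.

**Lemma 5.1.** *For every $M$ and all large $K$, we have $\mathbb P^\circ[D=\infty]>0$, $\tau_1<\infty$ a.s., and*
$$\mathbb P[\chi_0\ge n]+\hat{\mathbb P}[\chi\ge n]\le Cn^{-M}.$$

*Proof.* By (F1), choose $n$ so that the walk from $ne_1$ stays in $\{h\ge0\}$ with annealed probability at least $3/4$. Take $K$ so large that $-e_1,0,\dots,ne_1$ are all open with probability at least $3/4$. Walking straight to $ne_1$ shows that $\mathbb P^\circ[D=\infty]\ge(2\kappa)^n/2$.

Now apply (F1), and (F2) with an exponent $M'$, at first visits to vertices. Outside an event of probability $CL^{2d\alpha_0-M'}$, the walk leaves $B(L^2,L^{2\alpha_0})$ through its top, and the following holds for every visited $z$ in this box. The walk restarted at its first visit to $z$ stays higher than $h(z)-L$, and has an open ladder point other than $z$ lower than $h(z)+L$.

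Make a first attempt at the first ladder time at which the walk is on an open vertex. The attempt succeeds if the next step is forced and the resulting candidate is never violated. Once a failure is observed, make a new attempt at the first such ladder time from then on. By (5.1), given the past path and the list of its open vertices, each attempt succeeds with probability $\kappa\mathbb P^\circ[D=\infty]$.

On the event above, the first attempt is below height $L$, and successive attempts differ in height by at most $2L+2$. So the first $L/4$ attempts take place before the walk leaves the box. This gives
$$\mathbb P[\chi_0>CL^{2\alpha_0}]\le CL^{2d\alpha_0-M'}+Ce^{-cL}.$$
Finally, $M'$ is arbitrary and $\hat{\mathbb P}\le C\mathbb P$. ∎

Call *block* a finite marked path from $0$ in $\{h\ge0\}$ that ends at a candidate and violates all its earlier candidates. Summing (5.1) over the possible initial paths gives the following.

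**Lemma 5.2.** *The pieces of path between $\tau_k$ and $\tau_{k+1}$, $k\ge1$, translated to start at $0$, are i.i.d. Their law is that of the first piece under $\hat{\mathbb P}$, namely*
$$\hat{\mathbb P}[\text{the first block is }\zeta]=\mathbf E^\circ[p^\omega(\zeta)].\tag{5.2}$$
*If $I$ is the first $k\geq1$ with $h(X_{\tau_k})>s$, then the walk after $\tau_I$, seen from $X_{\tau_I}$, has law $\hat{\mathbb P}$. It is independent of the path up to $\tau_I$ and the conductances of the edges contained in $\{h\le s\}$, taken together.*

By (5.2), using blocks in which only the last step is forced,
$$(Z,J)\text{ takes each of the values }(e_1,1),\ (3e_1,5),\ (3e_1+e_i,4),\ i\le d,\text{ with positive probability.}\tag{5.3}$$
We put $\bar z=\hat{\mathbb E}[Z]$. By the law of large numbers, $X_n/n\to v=\bar z/\hat{\mathbb E}[J]$ a.s., where $v=0$ if $\hat{\mathbb E}[J]=\infty$.

## 6. Time spent in traps

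This section proves the central estimate of the paper.

**Theorem 6.1.** *Let $p\ge1$ and let $K$ be large. For all $a\geq1$ and $k\ge1$,*
$$\hat{\mathbb E}[\varphi_p(J/a)]\asymp V_p(a),\qquad \hat{\mathbb E}[\varphi_p(J/a);\ \chi\ge k]\le Ck^{-1}V_p(a).$$

Multiplying by $a^p$ and letting $a\to\infty$, we get
$$\hat{\mathbb E}[J^p]<\infty\iff\mathbf E[c_*^p]<\infty\ \text{ and }\ \mathbf E[b^{1-p}]<\infty.\tag{6.1}$$

Write $\varphi=\varphi_p$. We often use $\varphi(As)\le A^p\varphi(s)$ for $A\ge1$, and $V_p(a)\ge c\,\mathbf E[\varphi(c_*/a)]\ge ca^{-p}$.

### 6.1. Visits to one vertex

Assume that $-e_1$ is open. Let $\Lambda=\{x:h(x)\ge0,\ |x|<2k\}$, let $T$ be the exit time of $\Lambda$, and let $N_x$ be the number of visits to $x$ before $T$. Put
$$G(w,x)=E_w^\omega[N_x]=\pi(x)g(w,x).$$
The function $g$ is symmetric, $g(w,x)\le g(x,x)$, and $g(x,x)$ is the effective resistance between $x$ and $\Lambda^c$.

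Call *anchors* the origin and the good vertices of $\Lambda$. Using the directed open path from a good vertex, or the edge $[0,-e_1]$, we see that
$$g(z,z)\le Ce^{-2\lambda h(z)}\qquad\text{for every anchor }z.\tag{6.2}$$
Let $r$ be the largest diameter of $U\cup\partial U$, where $U$ runs over the connected components of the set of bad vertices of $\Lambda$ and $\partial U$ is the outer vertex boundary. Set $r=2$ if there is no such component. Thus $r\le4k+2$.

A *pattern* is a pair $(e,S)$, where $e$ is an edge and $S$ is either empty or a set of $m$ edges not containing $e$. All these edges are required to touch $\Lambda$. Put $b_\emptyset=1$, $b_S=1\wedge\max_{f\in S}c_*(f)$ otherwise, and
$$v_a(e,S)=b_S\,\varphi\Big(\frac{1+c_*(e)/b_S}{a}\Big).$$
For a deterministic pattern, $\mathbf E[v_a(e,S)]\le CV_p(a)$.

**Lemma 6.2.** *For each $x\in\Lambda$ there is a pattern $(e,S)$, depending on $\omega$ and lying within distance $r$ of $x$, with the following property. Let $w\in\Lambda$ be an anchor, or a vertex outside the bad component of $x$. Then*
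$$P_w^\omega[N_x\ge1]\le Ce^{Cr}b_S,\qquad G(x,x)\le Ce^{Cr}\big(1+c_*(e)/b_S\big).$$

*Proof.* Let $e$ be an edge at $x$ with the largest value of $c_*$, so that $\pi(x)\le Cc_*(e)e^{2\lambda h(x)}$. If $x$ is an anchor, take $S=\emptyset$ and use (6.2).

Otherwise, let $U$ be the component of $x$ in $\Lambda$ with the anchors removed. Let $t$ be the largest number such that $x$ is joined to $\partial U$ by a path of edges with $c_*\ge t$. Such a path can be chosen in $U\cup\partial U$, with length at most $Cr^d$. With (6.2), this gives
$$g(x,x)\le Ce^{Cr}(1+1/t)e^{-2\lambda h(x)}.$$

Let $A\subset U$ be the set of vertices joined to $x$ by edges with $c_*>t$. All boundary edges of $A$ have $c_*\le t$, and one of them has $c_*=t$. If $A=\{x\}$, then $t=c_*(e)$ and we take $S=\emptyset$.

If $A\ne\{x\}$, both endpoints of $e$ lie in $A$. They lie on $2d-1$ coordinate lines in total, and each of these lines contains at least two boundary edges of $A$. So we can choose a set $S$ of $m$ boundary edges with $\max_Sc_*=t$. The bound on $G(x,x)$ follows.

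The boundary of $A$ is a cutset, so $g(x,x)\ge ce^{-Cr}t^{-1}e^{-2\lambda h(x)}$. Since $w\notin U$, the function $g(w,\cdot)$ is harmonic on $U$. By (6.2) it is at most $Ce^{Cr}e^{-2\lambda h(x)}$ on $\partial U$, and hence at $x$. Therefore
$$P^\omega_w[N_x\ge1]=g(w,x)/g(x,x)\le Ce^{Cr}t.$$
This probability is also at most $1$, which completes the proof. ∎

Given $N_x\ge1$, the variable $N_x$ is geometric with mean $G(x,x)$. So $E_w^\omega[\varphi(N_x/a)]\le Ce^{Cr}v_a(e,S)$. Since $T=\sum_xN_x$, we have
$$\varphi(T/a)\le|\Lambda|^p\sum_{x\in\Lambda}\varphi(N_x/a).\tag{6.3}$$
In particular, with a constant depending on $k$,
$$E^\omega[\varphi(T/a)]\le C_k\sum_{(e,S)}v_a(e,S).\tag{6.4}$$

### 6.2. Upper bounds in Theorem 6.1

It suffices to show that $\hat{\mathbb E}[\varphi(J/a);k\le\chi<2k]\le Ck^{-1}V_p(a)$, and to sum over dyadic scales. On $\{D=\infty,\chi_0<2k\}$ we have $\tau_1<T$, so (6.4) handles bounded $k$. Let $k$ be large and put $L=k^{1/3}$.

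We cannot use Hölder's inequality to separate the duration of a block from its size, since no moment of $J$ can be spared. Instead we show that a large block contains an unlikely piece of path that avoids the trap.

*Step 1: Defects.* The walk started at $z$ *passes the test* if two things happen. It reaches height $h(z)+30L$ before leaving the ball of radius $k/10$ around $z$. At that moment, it has an unviolated candidate with height in $[h(z)+12L,h(z)+14L]$. The test is passed if the first $CL$ of the radii $\chi_i$ are at most $L$. So its annealed probability of failure is at most $CL^{1-M}$.

Fix $x\in\Lambda$. A *defect* is a piece of the trajectory of one of two kinds:

1. a piece before time $T$ that avoids $x$ and goes from a good vertex to a good vertex lower by at least $L$;
2. a failed test, started at the first visit to some $z\in\Lambda$ with $|z-x|>k/5$.

If $z,z'$ are good and $h(z')\le h(z)-L$, then $G(z,z')\le\pi(z')g(z,z)\le Ce^{-2\lambda L}$. Hence, from any starting point, a defect occurs with probability at most $CQ_x$, where
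$$Q_x=k^{2d}e^{-2\lambda L}+\sum_{z\in\Lambda,\ |z-x|>k/5}P_z^\omega[\text{the test fails}].$$
The variable $Q_x$ does not depend on the edges within distance $L$ of $x$.

*Step 2: If $r\le L$, $D=\infty$ and $k\le\chi_0<2k$, then a defect occurs.* Suppose that none does.

The height cannot drop by $10L$ before $T$. Otherwise, cutting at the first or last visit to $x$, we would find a piece that avoids $x$ and drops by at least $5L-1$. Its first and last good vertices are within distance $L$ of its ends, and give a defect of the first kind.

Consider the origin and the first point of the walk at distance at least $k/2$ from the origin. One of them, say $z$, satisfies $|z-x|>k/5$. The test at $z$ is passed, and it ends before $\tau_1$ because $\chi_0\ge k$. Since there is no drop of $10L$, the candidate it provides is a candidate of the whole walk, and is not violated up to time $\tau_1$. It is thus a regeneration time smaller than $\tau_1$, a contradiction.

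*Step 3: Separating the defect from the trap.* Assume $r\le L$, and let $\sigma$ be the first time at which a defect is completed. If $\sigma<T$, then $X_\sigma$ is an admissible starting point $w$ in Lemma 6.2.

If $N_x\ge2j-1$ and $\sigma<\infty$, then at least $j$ of the visits to $x$ occur before $\sigma$, or at least $j$ occur after it. In the first case the defect, which avoids $x$, starts after the $j$th visit. Apply the strong Markov property at that visit in the first case, and at $\sigma$ in the second. This gives
$$P^\omega[N_x\ge2j-1,\ \sigma<\infty]\le CQ_x\,e^{Cr}b_S\,\big(1-1/G(x,x)\big)^{j-1}.$$
Consequently,
$$E^\omega[\varphi(N_x/a);\ \sigma<\infty]\le CQ_xe^{Cr}v_a(e,S).$$

*Step 4: Averaging.* Use Step 3 when $r\le L$, and Lemma 6.2 alone when $r>L$. Insert these bounds in (6.3), and sum over the at most $k^C$ choices of $x$ and of a deterministic pattern $(e,S)$. When $r\le L$, only patterns within distance $L$ of $x$ are needed.

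Let $r'\ge r$ be the value of $r$ when the edges of the pattern are declared not normal. If all edges are a.s. normal, put $r'=r$. The law of $r'$ is that of $r$ conditioned on an event of probability bounded below. By (F3), for large $K$,
$$\mathbf E[e^{2Cr'}]\le C'k^d,\qquad\mathbf P[r'>L]\le C'k^de^{-L}.$$
The variable $r'$ is independent of $v_a(e,S)$, and so is the pair $(r',Q_x)$ when the pattern is within distance $L$ of $x$. By the Cauchy–Schwarz inequality,
$$\hat{\mathbb E}[\varphi(J/a);k\le\chi<2k]\le C'k^{C}V_p(a)\Big(\max_x\mathbf E[Q_x^2]^{1/2}+e^{-L/2}\Big)\le C'k^{C}L^{(1-M)/2}V_p(a).$$
Taking $M$ large proves the upper bounds.

### 6.3. Lower bound in Theorem 6.1

Let $e=[2de_1,(2d+1)e_1]$. Let $\Gamma$ consist of the points $je_1$, $0\le j\le4d+3$, and of the points at sup-distance at most $1$ from an endpoint of $e$. This set lies in $\{h\ge0\}$, and $(4d+3)e_1$ is its unique highest point. It remains connected when the endpoints of $e$ are removed.

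Let $t$ be the largest value of $c_*$ on the $m$ edges adjacent to $e$. Suppose that $t\le K$, that $c_*(e)>K^2t$, and that all other edges touching $\Gamma$ are normal. Then neither endpoint of $e$ is open.

With probability at least $ct$, the walk goes by unforced steps in $\Gamma$ to the best adjacent edge and crosses it. At each later step it leaves $e$ with probability at most $Ct/c_*(e)$. So it spends a time at least $c\,c_*(e)/t$ there with probability at least $1/2$. After leaving, with probability at least $c$, it goes by unforced steps in $\Gamma$ to $(4d+3)e_1$ and makes a forced step. The resulting path is a block, so (5.2) yields
$$\hat{\mathbb E}[\varphi(J/a)]\ge c\,\mathbf E\big[b\,\varphi(c_*/(ab));\ t\le K,\ c_*>K^2t\big],\qquad b=1\wedge t.$$
The event $\{t\le K,\ c_*\le K^2t\}$ contributes at most $Ca^{-p}$ to $V_p(a)$, while $\hat{\mathbb E}[\varphi(J/a)]\ge a^{-p}$. The event $\{t>K\}$ contributes at most $\mathbf E[\varphi(c_*/a)]$, which is at most a constant times the contribution of $\{t\le K\}$. This completes the proof of Theorem 6.1. ∎

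From now on, $K$ is fixed so that Theorem 6.1 holds for $p=1,2,3$ and Lemma 5.1 holds with a sufficiently large $M$.

## 7. Tails of regeneration times

**Proposition 7.1.** *Under (S1), (S2) or (S3), we have $\hat{\mathbb P}[J>a]\in\mathrm{RV}(-\alpha)$ and $\hat{\mathbb P}[J>a]\asymp V(a)$. Under (S1) or (S2), the ratio $\hat{\mathbb P}[J>a]/W(a)$ has a limit in $(0,\infty)$.*

Theorem 6.1 reduces the problem to a finite box. There the relevant expectations are rational functions, so their limits exist without having to be computed.

*Proof.* Let $z=a/(a+1)$ and, for integers $j\ge0$, let
$$\Psi_j(a)=\hat{\mathbb E}\big[(1-z^J)^2z^{jJ}\big].$$
By Theorem 6.1, $\Psi_0\asymp V$. We shall prove that, for each $j$ and each $q>0$,
$$\Psi_j(qa)=q^{-\alpha}\Psi_j(a)+o(V(a)).\tag{7.1}$$
Under (S1) or (S2), we shall prove the stronger statement that $V\asymp W$ and $\Psi_j/W$ converges.

*Step 1: These statements suffice.* Let $\nu_a$ be the image under $z^J$ of the measure $(1-z^J)^2\hat{\mathbb P}/V(a)$. These are measures on $[0,1]$ whose masses are bounded above and below. Take $a\to\infty$ along a sequence for which $\nu_a\to\nu$. Outside a countable set of $x>0$,
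$$\hat{\mathbb P}[J>xa]/V(a)\to H(x):=\int_{[0,e^{-x})}(1-w)^{-2}\nu(dw).$$
By (7.1) and convergence of moments, $\nu_{qa}V(qa)/V(a)\to q^{-\alpha}\nu$. Hence $H(x)=H(1)x^{-\alpha}$.

Also, for fixed $\delta$ and large $a$,
$$\hat{\mathbb E}[(J/a)^2;J\le\delta a]\le C\delta^2\Psi_0(\delta a)\le C\delta^{2-\alpha}V(a),$$
so $\nu(\{1\})=0$. The mass of $\nu$ is therefore a fixed positive multiple of $H(1)$. Every sequence has a subsequence of this kind. It follows that the tail of $J$ is in $\mathrm{RV}(-\alpha)$ and is asymptotic to a fixed multiple of $\Psi_0$.

*Step 2: Reduction to rational functions.* Fix $k$ and $j$, and put
$$F_a(\omega)=\frac{\mathbf 1\{-e_1\text{ is open}\}}{\mathbf P[-e_1\text{ is open}]}\sum_{\text{blocks }\zeta\subset\Lambda}p^\omega(\zeta)\,(1-z^{|\zeta|})^2z^{j|\zeta|}.$$
By (5.2) and Theorem 6.1, $|\Psi_j(a)-\mathbf E[F_a]|\le Ck^{-1}V(a)$. So it is enough to prove the convergence and scaling statements for $\mathbf E[F_a]$, with $k$ fixed.

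The position of the walk, its running maximum, its unviolated candidates, and whether the current time is a ladder time or a candidate, together form a finite Markov chain killed at $T$. Thus $F_a$ is a linear combination of entries of matrices $(I-z^iP)^{-1}$, where $P$ is the transition matrix of this chain. Once it is specified which edges are normal, $F_a$ is a rational function of $a$ and of finitely many conductances.

We use the following observation. Let $R(x,y,u)$ be rational, with $u\in(0,\infty)^l$. Consider a sequence of values of $(x,y)$ along which every nonconstant ratio of two monomials in $(x,y)$ occurring in $R$ tends to $0$ or $\infty$. The numerator and the denominator then each have a dominant monomial. If $R$ stays bounded, it converges locally uniformly in $u$ outside a closed Lebesgue-null set. The limit depends only on which ratios tend to $0$. Such convergence suffices for integration against measures converging to an absolutely continuous limit.

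Split $\mathbf E[F_a]$ according to the edge $e$ with the largest conductance and the set $S$ of the $m$ smallest ones, among the edges touching $\Lambda$. Break ties by a fixed order. Fix $(e,S)$ and multiply $F_a$ by the indicator of this choice. Write $t=c_*(e)$, $\bar t=1\vee t$ and $\Phi(t,a)=\mathbf E[F_a\mid c_*(e)=t]$.

A path has at most $|\Lambda|$ candidates before $T$. So (6.4) with $p=2$ gives two bounds:
$$F_a\le C\sum_{S'\not\ni e}b_{S'}\,\varphi_2\Big(\frac{\bar t}{ab_{S'}}\Big),\qquad F_a\le C\min\Big\{1,\ \frac{\bar t}a,\ \frac{\bar t^{\,2}}{a^2b_S}\Big\}.\tag{7.2}$$
Here $S'$ is empty or has $m$ elements. In the first bound, the terms of (6.4) with $S'\ni e$ are absorbed by the term $S'=\emptyset$.

Under (S2) or (S3), put $w(y)=\mathbf E[\min\{1,y,y^2/b\}]$. Since $0<m\beta<1$, Karamata's theorem gives $w(y)\sim Cy\,\mathbf P[c_*<y]^m$ as $y\to0$. We have
$$\Phi(t,a)\le Cw(\bar t/a),\qquad V(a)\asymp\mathbf E[w((1\vee c_*)/a)].\tag{7.3}$$
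For the lower bound on $V$, restrict $b$ to $[y/2,y]$ when $y=c_*/a$ is small.

*Step 3: Three limits.*

**(a)** *Under (S1) or (S3), for each $B$, the ratio $\mathbf E[F_a;\,t\ge a/B]/\mathbf P[c_*>a]$ converges.*

Fix the other conductances and put $t=au$. Then $F_a$ is bounded and rational in $(1/a,u)$. The measures $\mathbf P[c_*/a\in du]/\mathbf P[c_*>a]$ converge weakly on $[1/B,\infty)$ to $\alpha u^{-\alpha-1}du$. Apply the observation, and then bounded convergence in the other conductances.

**(b)** *Under (S2) or (S3), for each fixed $t$, the ratio $\Phi(t,a)/w(1/a)$ converges.*

Fix the conductances outside $S$ and put $c_*(f)=u_f/a$ for $f\in S$. By (7.2), the rational function $aF_a$ is bounded. The law of $u$, divided by $\mathbf P[c_*<1/a]^m$, converges to $\prod_f\beta u_f^{\beta-1}du_f$ on bounded sets. By (7.2) and Karamata's theorem, the normalized contribution of $\{\max_fu_f>U\}$ is asymptotically $O(U^{m\beta-1})$. Apply the observation. The bound (7.2) is uniform in the remaining conductances, so we may integrate over them.

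**(c)** *Under (S3), there is a finite set $\Theta\subset(0,1)$ with the following property. Suppose that $t\to\infty$, $a/t\to\infty$, and $t/a^\theta$ tends to $0$ or $\infty$ for each $\theta\in\Theta$. Then $\Phi(t,a)/w(t/a)$ converges, and the limit depends only on which of these alternatives hold.*

Put $x=1/t$, $y=t/a$ and $c_*(f)=u_fy$ for $f\in S$. Then $F_a/y$ is bounded and rational in $(x,y,u)$. A nonconstant ratio of monomials either tends to $0$ or $\infty$ automatically, or is a power of $t/a^\theta$ for one of finitely many $\theta\in(0,1)$. The rest of the argument is that of (b), with $y$ in place of $1/a$.

*Step 4: Conclusion.* Under (S1), Potter's bounds give
$$b\,\mathbf E\big[\varphi_2((1\vee c_*)/(ab))\,\big|\,b\big]\le Cb^{1-\alpha-\varepsilon}W(a).$$
The right side is integrable, so $V\asymp W$. For fixed $b$, the part of the left side coming from $\{c_*<a/B\}$ is asymptotically at most $Cb^{-1}B^{\alpha-2}W(a)$. By the first bound in (7.2) and dominated convergence, we may let $B\to\infty$ in (a). Hence $\mathbf E[F_a]/W(a)$ converges.

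Under (S2), Potter's bounds give $w(\bar t/a)\le C\bar t^{\,\alpha+\varepsilon}w(1/a)$. The conclusion follows from (7.3), (b) and dominated convergence.

Under (S3), it suffices to treat $q>1$. Consider the measure $w(\bar t/a)\mathbf P[c_*\in dt]$, whose mass is $\asymp V(a)$. For fixed $\varrho>1$, the interval $[t_0,\varrho t_0]$ has mass asymptotic to
$$\alpha\log\varrho\;w(t_0/a)\,\mathbf P[c_*>t_0]\qquad\text{as }t_0\wedge(a/t_0)\to\infty.$$
This expression is asymptotically unchanged when $t_0$ is multiplied by a constant. Any fixed number of consecutive such intervals thus have asymptotically equal masses. So each of them has mass $o(V(a))$.

Fix $\eta>0$, take $B$ large, and split $\mathbf E[F_{qa}]-q^{-\alpha}\mathbf E[F_a]$ according to the value of $t$.

- The values $t\le B$ contribute $o(V(a))$, by (b).
- The values $t\ge qa/B$ in the first term and $t\ge a/B$ in the second together contribute $o(V(a))$, by (a).
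- The intervals $[a^\theta/B,Ba^\theta]$, $\theta\in\Theta$, and the interval $[a/B,qa/B]$ contribute at most $\eta V(a)$ for large $a$, by the preceding paragraph.
- For all other $t$, (c) gives $|\Phi(t,qa)-q^{-\alpha}\Phi(t,a)|\le\eta\,w(t/a)$ if $B$ is large enough. These values contribute at most $C\eta V(a)$.

This proves (7.1). ∎

## 8. From annealed to quenched estimates

We follow the variance method of Bolthausen and Sznitman [BS], with martingale differences as in [BZ, RS]. The idea of separating the meeting of two walks from the duration of the blocks in which they meet comes from [Sc, DS].

### 8.1. Two walks in the same environment

Let $A_y$ be the event that $y$ is a candidate. Sharper intersection bounds appear in [RS, DS], under other assumptions. The following one is enough here.

**Lemma 8.1.** *We have $\sum_{y:\,h(y)\le n}\mathbf E\big[P^\omega[A_y]^2\big]\le Cn^{2/3}$.*

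*Proof.* Consider two independent walks in one environment of law $\mathbf P^\circ$. Let $q_n$ be the probability that both exceed height $n$ before going below $0$, and that until then they share no vertex higher than a constant $H$, chosen below.

By the two-walk form of (5.1), $q_n\mathbf E[P^\omega[A_y]^2]$ is the probability that $y$ is a common candidate after which the translated walks realize this event. Candidates differ in height by at least $1/\sqrt d$. So at most $\sqrt d\,H+1$ of these events, with $h(y)\le n$, can occur together. It therefore suffices to prove that $q_n\ge cn^{-2/3}$.

*Step 1: Independent walks.* Let $u$ be a unit vector orthogonal to $\bar z$. Then $u\cdot Z$ is centered, and it has positive variance by (5.3). Let $B,N$ be large integers and $N_j=B^jN$. Since $u$ is not parallel to $\vec\ell$, we can choose $y,y'$, as high as we wish, with
$$|h(y)-h(y')|\le1,\qquad u\cdot(y-y')\ge\sqrt N.$$
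Run two independent walks of law $\hat{\mathbb P}$ from $y$ and $y'$. Number their blocks starting from $N$, and let $Y_k,Y'_k$ be the starting points of the blocks numbered $k$. Let $\mathcal G_j$ be the event that:

- for both walks, the blocks numbered in $[N_j,N_{j+1})$ have radius at most $N_j^{0.05}$;
- for all $k,k'\in[N_j,N_{j+1}]$, we have $|Y_k-Y_{k'}-(k-k')\bar z|\le N_j^{0.05}|k-k'|^{1/2}$, and likewise for $Y'$;
- the increment of $u\cdot(Y_k-Y_k')$ from $k=N_j$ stays above $-\sqrt{N_j}/2$ up to $k=N_{j+1}$, where it is at least $\sqrt{N_{j+1}}$.

These events are independent. For fixed $B$, the first two conditions have probability tending to $1$ as $N\to\infty$, by Lemma 5.1 and the Marcinkiewicz–Zygmund inequality. By Donsker's theorem and the reflection principle, the third has limiting probability at least $c/\sqrt B$, with $c$ independent of $B$. Choosing $B$ and then $N$ large, we ensure that each $\mathcal G_j$ has probability at least $B^{-2/3}$.

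Suppose that $\mathcal G_j$ occurs for all $j<j_0$. For $k\le N_{j_0}$ we then have
$$u\cdot(Y_k-Y'_k)\ge\tfrac12\sqrt{k/B},$$
and both heights equal $h(y)+(k-N)h(\bar z)+O(k^{0.55})$, with constants independent of $N$.

If block $k$ of one walk came within distance $1$ of block $k'$ of the other, with $k,k'<N_{j_0}$, comparing heights would give $|k-k'|=O(k^{0.55})$. The first two conditions would then give $u\cdot(Y_k-Y_k')=O(k^{1/3})$. This is impossible for large $N$. Taking $j_0=\log_Bn+O(1)$, we see that, with probability at least $cn^{-2/3}$, the two paths stay at distance greater than $1$ from each other until they exceed height $n$.

*Step 2: One environment.* Put $H=h(y)\vee h(y')$. Fix a path in $\{h\ge0\}$ from $0$ to $y$ that stays below $h(y)-4$ until a final straight run in the direction $e_1$. Fix a similar path to $y'$.

On $\mathcal G_0$, the vertices of height at most $H+1$ of either walk of Step 1 are within $O(N^{0.05})$ of its starting point. So neither walk comes within distance $1$ of the other walk's initial path.

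Require the vertices of both initial paths, other than $y,y'$, to be open, and require the two walks to follow these paths. This has probability at least $c$. Let $\zeta,\zeta'$ be continuations as in Step 1, stopped on exceeding height $n$. They use disjoint sets of edges. The only edges they share with the initial paths are those at $y-e_1$ and $y'-e_1$, respectively.

Their conditional joint probability is thus $\mathbf E^\circ[p^\omega(\zeta-y)]\,\mathbf E^\circ[p^\omega(\zeta'-y')]$. Summing over $\zeta,\zeta'$ gives $q_n\ge c\,\mathbb P^\circ[D=\infty]^2n^{-2/3}$. ∎

### 8.2. A variance bound

**Proposition 8.2.** *Let $a\ge1$, and let $f$ be a function of $(Z_k,J_k)_{1\le k\le n}$ with $|f|\le1$. Assume that $f$ is $1$-Lipschitz for the distance $\sum_k(|Z_k-Z_k'|/\sqrt n+|J_k-J_k'|/a)$. Then*
$$\mathbf{Var}\big(E^\omega[f]\big)\le Cn^{-1/4}\big(1+nV(a)\big).$$

*Proof.* Let $R=n^{\varepsilon}$, with $\varepsilon=1/(12(4d+3))$, and let $\rho=(n+3)R$. Let $\mathcal N$ be the event that $\chi_k\le R$ for all $k\le n^2$. For $M$ large, $\mathbb P[\mathcal N^c]\le Cn^{-2d-1}$.

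If $\tau_k\le\sigma$, then $\tau_1,\dots,\tau_k$ are the first $k$ candidates not violated by time $\sigma$. So, on $\mathcal N$, $f$ agrees with a bounded function of the path stopped on leaving the ball of radius $\rho$.

Order the edges touching this ball by the height of their higher endpoint, and let $\mathcal F_i$ be generated by the first $i$ conductances. For a random variable $Y$, put $\delta_i(Y)=\mathbb E[Y\mid\mathcal F_i]-\mathbb E[Y\mid\mathcal F_{i-1}]$. Then
$$\mathbf{Var}(E^\omega[f])\le\sum_i\mathbf E[\delta_i(f)^2]+C\,\mathbb P[\mathcal N^c].$$
We have $\mathbf E[\delta_i(Y)^2]\le\mathbf E[E^\omega[Y]^2]$. Moreover, $\delta_i(Y)=0$ if $E^\omega[Y]$ does not depend on the $i$th conductance.

*Step 1: Resampling blocks.* Let $e$ be the $i$th edge and $s$ the height of its higher endpoint. Let $I$ and $I'$ be the first indices $k\ge1$ with $h(X_{\tau_k})>s-4R$ and $h(X_{\tau_k})>s$, respectively. Then $I'-I\le CR$. Obtain $\tilde f$ from $f$ by replacing the blocks numbered in $[I,I')$ with independent copies.

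By Lemma 5.2, $\delta_i(\tilde f)=\delta_i(\bar f)$, where $\bar f$ is the average of $f$ over fresh copies of all the blocks numbered $I$ or more. If $s\le4R$, then $\bar f$ is constant. Otherwise, on $\mathcal N$, it agrees with a bounded function of the path stopped on exceeding height $s-2$. The law of this stopped path does not depend on $c_*(e)$. So $\mathbf E[\delta_i(\tilde f)^2]\le C\mathbb P[\mathcal N^c]$.

Trajectories that never touch $e$ contribute nothing to $\delta_i(f-\tilde f)$. Hence
$$\mathbf E[\delta_i(f)^2]\le C\,\mathbf E\big[E^\omega[\Xi;\ X\text{ touches }e,\ \mathcal N]^2\big]+C\mathbb P[\mathcal N^c],\tag{8.1}$$
where
$$\Xi=2\wedge\sum_{I\le k\le I+CR}\big(|Z_k-\tilde Z_k|/\sqrt n+|J_k-\tilde J_k|/a\big),$$
and tildes denote the independent copies. By Theorem 6.1, $\mathbb E[\Xi^2]\le CR^2(n^{-1}+V(a))$.

*Step 2: Summing over edges.* On $\mathcal N$, an edge with $s\le10R$ can be touched only if it lies within $CR^2$ of the origin. There are at most $CR^{2d}$ such edges, and for each of them the first term in (8.1) is at most $C\mathbb E[\Xi^2]$.

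Let $s>10R$. On $\mathcal N$, touching $e$ implies $A_y$ for some $y$ within $CR^2$ of $e$, with $s-10R<h(y)\le s-9R$. The event $A_y$ is determined before $\tau_I$, and $P^\omega[A_y]$ depends only on edges in $\{h\le s-4R\}$. By the Cauchy–Schwarz inequality and Lemma 5.2,
$$\mathbf E\big[E^\omega[\Xi;A_y]^2\big]\le\mathbf E\big[P^\omega[A_y]\,E^\omega[\Xi^2;A_y]\big]=\mathbf E\big[P^\omega[A_y]^2\big]\,\mathbb E[\Xi^2].$$
Each edge involves at most $CR^{2d}$ vertices $y$, and each $y$ is involved with at most $CR^{2d}$ edges. Lemma 8.1 now gives
$$\mathbf{Var}(E^\omega[f])\le CR^{4d+2}\rho^{2/3}\big(n^{-1}+V(a)\big)+C\rho^d\,\mathbb P[\mathcal N^c].$$
The result follows from our choice of $\varepsilon$. ∎

Let $a_n$ be regularly varying with positive index, with $nV(a_n)=O(1)$. Let $\bar\mu_n$ be either $\hat{\mathbb E}[J\wedge a_n]$ or, if it is finite, $\hat{\mathbb E}[J]$. Set
$$\mathcal Z_n(t)=\frac1{\sqrt n}\sum_{1\le k\le nt}(Z_k-\bar z),\qquad\mathcal J_n(t)=\frac1{a_n}\sum_{1\le k\le nt}(J_k-\bar\mu_n).$$

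**Corollary 8.3.** *If $\mathcal Z_n$, $\mathcal J_n$ or $(\mathcal Z_n,\mathcal J_n)$ converges in law under $\mathbb P$, in the Skorokhod topology, to a Lévy process, then it converges to the same limit under $P^\omega$ for $\mathbf P$-a.e. $\omega$.*

*Proof.* On a compact time interval, the Skorokhod distance is at most the uniform distance. So Proposition 8.2 applies to bounded Lipschitz functionals of these processes. Take a countable convergence-determining family of such functionals. By the Borel–Cantelli lemma, quenched convergence holds along $n_j=j^5$.

For $n_j\le n<n_{j+1}$, the ratios $n/n_j$ and $a_n/a_{n_j}$ tend to $1$. Also,
$$n|\bar\mu_n-\bar\mu_{n_j}|\le n\,|a_n-a_{n_j}|\,\hat{\mathbb P}[J>a_n\wedge a_{n_j}]=o(a_n).$$
Convergence therefore extends to the full sequence. ∎

## 9. Proofs of the main theorems

Let $N(n)$ be the number of regeneration times in $[1,n]$.

### 9.1. Proof of Theorem 3.1

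Since $b(1\wedge y)\le b\wedge y\le1\wedge y$, Theorem 6.1 gives
$$1-\hat{\mathbb E}[e^{-J/a}]\asymp V_1(a)\asymp1/s(a),\qquad V(a)\le C/s(a).$$
The function $s$ is continuous, nondecreasing and unbounded. For large $j$, choose $a_j$ with $s(a_j)=2^j$.

Fix an integer $A$, and let $k$ be $A2^j$ or $\lfloor2^j/A\rfloor$. Apply Proposition 8.2 to $f=\exp(-\sum_{1\le i\le k}J_i/a_j)$. The variances are summable in $j$, so $E^\omega[f]-\hat{\mathbb E}[e^{-J/a_j}]^k\to0$ a.s. By Markov's inequality, for a.e. $\omega$,
$$\limsup_jP^\omega\Big[\sum_{i=1}^{A2^j}J_i\le a_j\Big]\le Ce^{-cA},\qquad\limsup_jP^\omega\Big[\sum_{i=1}^{\lfloor 2^j/A\rfloor}J_i>a_j/2\Big]\le C/A .$$
Since $\tau_1<\infty$ and $N$ is monotone, the asserted bounds hold with $N(n)$ in place of $h(X_n)$. Finally, $h(X_n)/N(n)\to h(\bar z)>0$ a.s. ∎

### 9.2. Proof of Theorem 3.2

By (6.1), condition (1) is equivalent to $\hat{\mathbb E}[J^2]<\infty$. Write $\mu=\hat{\mathbb E}[J]$.

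*(1) implies (2).* By Donsker's theorem and Corollary 8.3 with $a_n=\sqrt n$, the partial sums of $Z_k-vJ_k$ satisfy a quenched invariance principle. Almost surely, $N(n)/n\to1/\mu$ and $\max_{k\le n}(\chi_k+J_k)=o(\sqrt n)$. Thus, uniformly on compact time intervals,
$$X_{\lfloor nt\rfloor}-ntv=\sum_{1\le k<N(nt)}(Z_k-vJ_k)+o(\sqrt n).$$
This gives (2), with $\Sigma=\mathrm{Cov}(Z-vJ)/\mu$. If $u\cdot(Z-vJ)=0$ a.s., the first two values in (5.3) give $u\cdot e_1=u\cdot v=0$, and the others give $u=0$. So $\Sigma$ is positive definite.

*(2) implies (3).* Average over $\omega$.

*(3) implies (1).* The vector $v$ must be the velocity, so $\mu<\infty$ and $h(v)=h(\bar z)/\mu$. We have $\tau_k\le n$ if and only if $h(X_n)\ge h(X_{\tau_k})$. Take $n=\lfloor k\mu\pm A\sqrt k\rfloor$, and use (3) together with the central limit theorem for $h(X_{\tau_k})$. It follows that $(\tau_k-k\mu)/\sqrt k$ is tight.

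If $\phi$ is the characteristic function of $J$, tightness gives $k(1-|\phi(\theta/\sqrt k)|^2)\le C$ for some small $\theta>0$ and all $k$. By Fatou's lemma, the difference of two independent copies of $J$ has finite variance. Hence so does $J$. ∎

### 9.3. Proof of Theorem 3.3

Under (S1), (S2) or (S3), Proposition 7.1 places $J$ in the domain of attraction of an $\alpha$-stable law, with a normalization $a_n$ as stated.

Under (G), the function $a^2V(a)=\mathbf E[b\,((c_*/b)\wedge a)^2]$ is slowly varying. This implies $\mathbf E[b;\,c_*/b>\delta a]=o(V(a))$ for each $\delta>0$. Since
$$V_3(a)\le\delta V(a)+\mathbf E[b;\,c_*/b>\delta a],$$
we get $V_3=o(V)$. Theorem 6.1 with $p=2,3$ then gives $a^2\hat{\mathbb P}[J>a]=o(\hat{\mathbb E}[(J\wedge a)^2])$. So $J$ is in the domain of attraction of the normal law, with $nV(a_n)\asymp1$ and $a_n/\sqrt n\to\infty$.

Take $\bar\mu_n=\mu=\hat{\mathbb E}[J]$ if $\alpha>1$, and $\bar\mu_n=\hat{\mathbb E}[J\wedge a_n]$ otherwise. In all cases $\sqrt n\,\bar\mu_n=o(a_n)$. By the classical functional limit theorems and Corollary 8.3, for a.e. $\omega$, under $P^\omega$, the process $\mathcal J_n$ converges to a stable process $\mathcal S^0$ without negative jumps, and $\mathcal Z_n$ is tight.

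Fix $t>0$. The time $\Delta_{nt}$ lies between $\tau_k$ and $\tau_{k+1}$ for an index $k=nt/h(\bar z)+O(\sqrt n)$, where the error is bounded in $P^\omega$-probability. Since $\mathcal S^0$ is a.s. continuous at each fixed time,
$$\frac{\Delta_{nt}-nt\bar\mu_n/h(\bar z)}{a_n}-\mathcal J_n\big(t/h(\bar z)\big)\to0$$
in $P^\omega$-probability. This proves the first assertion, with $\mu_n=\bar\mu_n/h(\bar z)$ and $\mathcal S_t=\mathcal S^0_{t/h(\bar z)}$.

If $\alpha>1$, put $k=N(nt)$, so that $k/n\to t/\mu$ a.s. Continuity of $\mathcal S^0$ at $t/\mu$ gives $J_k=o(a_n)$ in probability. Since $\bar z=\mu v$,
$$X_{\lfloor nt\rfloor}-ntv=(X_{\tau_k}-k\bar z)-v(\tau_k-k\mu)+O(J_k)=-a_nv\,\mathcal J_n(t/\mu)+o(a_n)$$
in $P^\omega$-probability. As $\mathcal S^0_{t/\mu}=\mathcal S_{t\,h(v)}$, the second assertion follows. ∎
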